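# Generic regularity of min-max minimal hypersurfaces in positive Ricci curvature up to dimension 11

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed manifold of dimension 9, 10 or 11, we prove that for an open and dense set of metrics of positive Ricci curvature the min-max width is realized by a unique minimal boundary, and that this hypersurface is smooth. In all higher dimensions we lower the generic bound on the dimension of its singular set by more than three. The first step holds for every metric of positive Ricci curvature: a min-max hypersurface minimizes area in a neighbourhood of its entire singular set.

## 1. Introduction

Let $N$ be a closed connected manifold of dimension $n+1\ge 8$. Let $\mathcal R$ be the space of smooth metrics on $N$ with $\mathrm{Ric}>0$, with the $C^\infty$ topology. Write $P$ for perimeter. The *width* is
$$W(g)=\inf\ \sup_t P_g(E_t)>0,$$
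where the infimum is over $L^1$-continuous paths of sets of finite perimeter from $\emptyset$ to $N$. It is continuous in $g$.

A *minimal boundary* is a nonempty set $\Sigma=\partial E=\operatorname{spt}|D1_E|$, with $E$ open and of finite perimeter, such that:

- $\Sigma$ is stationary, and is smooth and embedded outside a closed set $\operatorname{sing}\Sigma$ of Hausdorff dimension at most $n-7$;
- **(T)** if a small open geodesic ball misses $\Sigma$, then the points of $\Sigma$ on its boundary are regular.

Property (T) is automatic if $\Sigma$ is locally area-minimizing or has finite index [B, Lemma 3.1].

Let $\mathcal M(g)$ be the set of minimal boundaries of area $W(g)$. For $g\in\mathcal R$, one-parameter min-max theory [P, SS] produces a member of $\mathcal M(g)$ of index one ([Z, R, B]; see Remark 6). By (2.4) below, $\mathcal M(g)$ is also the set of minimal boundaries of least area.

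The *generic regularity problem* asks whether the singularities of min-max hypersurfaces disappear after a small perturbation of the metric.

### Previous results

- **Area minimizers.** Generic smoothness is due to Hardt–Simon [HS] and Smale [Sm] in dimension 8, to Chodosh–Mantoulidis–Schulze [CMS] in dimensions 9 and 10, and to Chodosh–Mantoulidis–Schulze–Wang [CMSW] in dimension 11. These results give no closed hypersurface when $\mathrm{Ric}>0$, since then no two-sided closed minimal hypersurface is stable.
- **Min-max in dimension 8.** Chodosh–Liokumovich–Spolaor [CLS] proved that a generic metric with $\mathrm{Ric}>0$ admits a smooth minimal hypersurface. Li–Wang removed the curvature assumption [LW1], and then treated all locally stable minimal hypersurfaces [LW2].
- **Min-max in dimension at least 9.** For $\mathrm{Ric}>0$, isolated singularities with regular tangent cones can be perturbed away [CLS, BM]. Bellettini–Marshall-Stevens [BM] proved that the min-max hypersurface minimizes area near each *isolated* singularity.

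To my knowledge, generic smoothness of min-max hypersurfaces was open in every dimension at least 9, even for $\mathrm{Ric}>0$, and no generic improvement of the bound $n-7$ was known there.

### New results

**Theorem 1.**

(a) *If $8\le n+1\le 11$, there is an open dense set of $g\in\mathcal R$ for which $\mathcal M(g)$ consists of a single hypersurface, and this hypersurface is smooth, closed, embedded, nondegenerate and of index one.*

(b) *If $n+1\ge12$, there is a residual set of $g\in\mathcal R$ for which $\mathcal M(g)$ consists of a single hypersurface $\Sigma$, and*
$$\dim\operatorname{sing}\Sigma\le n-10-\epsilon_n .$$
*Here $\epsilon_n\in(0,1)$ is the constant of Theorem 3.*

In particular, a generic metric of positive Ricci curvature in dimension 9, 10 or 11 admits a smooth closed embedded minimal hypersurface. The curvature assumption is essential to our proof, and we make no claim for general metrics.

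**Theorem 2.** *For every $g\in\mathcal R$ there is $\delta>0$, locally uniform in $g$, with the following property. Let $U$ be a finite union of geodesic balls $B_{r_i}(x_i)$ with $\sum_i r_i^{n-3}\le\delta$. Then every $\partial E\in\mathcal M(g)$ minimizes perimeter in $U$:*
$$P(E)\le P(F)\quad\text{whenever } E\triangle F\Subset U .$$
*In particular, $\partial E$ minimizes area in a neighbourhood of its whole singular set, and all its tangent cones are area-minimizing.*

### Method

Theorem 2 rests on the idea that Bellettini and Workman [BW] used to exclude a touching point of a min-max CMC hypersurface (see also [B, BM]). When $\mathrm{Ric}>0$, sliding along distance level sets lowers the energy, even if a set of small capacity is held fixed. The energy saved pays for a local surgery, and the resulting path contradicts the min-max characterization. We implement this with a conformally changed distance, which lets us hold arbitrarily many balls fixed with uniform constants.

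We then want to apply the following result.

**Theorem 3** ([CMSW, Theorem 1.4 and Corollary 1.6]). *Let $\mathscr F$ be a family of pairwise disjoint minimizing boundaries in a Riemannian manifold $V^{n+1}$ without boundary. Suppose that their singular sets lie in a common compact subset of $V$. Let $\mathfrak T$ be a Lipschitz function on their union that is constant on each member. Then for almost every $t$, each member on which $\mathfrak T=t$ is smooth if $n+1\le 11$, and has singular set of dimension at most $n-10-\epsilon_n$ if $n+1\geq 12$. Here $\epsilon_n>0$ is a dimensional constant, which we may take less than 1.*

Min-max hypersurfaces of nearby metrics are unstable and in general cross each other, so the disjointness hypothesis requires work. The sliding estimate shows that $W$ is semiconcave under conformal changes. We deduce that, at almost every metric, the min-max hypersurface can be differentiated with respect to the metric. We then find a perturbation that moves it strictly to one side near its singular set.

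We use the standard regularity and compactness theory of perimeter minimizers without further comment.

## 2. Sliding at variable speed

Let $\mathrm{Ric}\ge\kappa>0$, and let $\Sigma=\partial E$ be a minimal boundary. Let $\eta\in C^\infty(N)$ and $\Omega=\{\eta>0\}$. Assume that for some $b>0$,
$$\operatorname{tr}_{e^\perp}\nabla^2\eta+\mathrm{Ric}(e,e)\,\eta\ge b\,\eta\quad\text{for every unit vector $e$ based in }\Omega. \tag{2.1}$$

Along a curve of length $s$ in the metric $\hat g=\eta^{-2}g$, the function $\log\eta$ changes by at most $s\|\nabla\eta\|_\infty$. Hence $\hat g$ is complete on $\Omega$. Let $d$ be the $\hat g$-distance to $\Sigma\cap\Omega$, with $d=\infty$ off $\Omega$ and on components of $\Omega$ that miss $\Sigma$. The same observation gives
$$\operatorname{dist}_g(y,\Sigma)\le s\,e^{s\|\nabla\eta\|_\infty}\,\eta(y)\quad\text{if } d(y)\le s. \tag{2.2}$$
For $s\ge0$ put
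$$E_s=E\cup\{d<s\},\qquad E_{-s}=E\setminus\{d<s\}.$$

For $x\in\operatorname{reg}\Sigma\cap\Omega$, let $\gamma_x$ be the unit-speed $\hat g$-geodesic leaving $E$ orthogonally at $x$. If $d(\gamma_x(s))=s$, let $J_s(x)$ be the $g$-Jacobian of $x\mapsto\gamma_x(s)$. Otherwise put $J_s(x)=0$.

**Lemma 4.** *The path $s\mapsto E_s$ is $L^1$-continuous. For $s>0$, the function $J_s(x)$ is nonincreasing in $s$, and*
$$P(E_s)\le\mathcal H^n(\Sigma\setminus\Omega)+\int_{\Sigma\cap\Omega}J_s,\qquad J_s(x)\le\exp\Big(-b\int_0^s t\,\eta(\gamma_x(t))^2\,dt\Big). \tag{2.3}$$
*The same holds for $E_{-s}$, using the inward geodesics.*

*Proof.* By (2.2), $\partial E_s\subset(\Sigma\setminus\Omega)\cup(\{d=s\}\setminus E)$. A shortest $\hat g$-geodesic from a point of $\{d=s\}\setminus E$ to $\Sigma$ ends at a regular point $x$, by (T). So that point equals $\gamma_x(s)$, and the area formula gives the first inequality.

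Before the cut time, the parallel hypersurfaces near $\gamma_x$ are smooth and move with $g$-normal speed $\eta$. Let $\nu$ be their unit normal, $A$ their second fundamental form and $H=\operatorname{div}\nu$. Along $\gamma_x$,
$$(\log J)'=\eta H,\qquad \eta'=\eta\,\partial_\nu\eta,$$
$$H'=-\operatorname{tr}_{\nu^\perp}\nabla^2\eta+H\partial_\nu\eta-\big(|A|^2+\mathrm{Ric}(\nu,\nu)\big)\eta .$$
By (2.1), $(H/\eta)'\le-b$. Since $H(0)=0$, we get $(\log J)'\le-bs\eta^2$, which proves the claims about $J$.

Each level set $\{d=s\}$ therefore has zero volume. This gives continuity. ∎

Take $\eta\equiv1$ and $b=\kappa$. Then $E_s$ is the distance sweepout used in [Z], and it runs from $\emptyset$ to $N$. For $f\in C^\infty(N)$, the same parametrization bounds its perimeter in the metric $e^{2f/n}g$ by $e^{|s|\|\nabla f\|_\infty-\kappa s^2/2}\int_\Sigma e^f$. Maximizing over $s$ gives
$$W(e^{2f/n}g)\le e^{\|\nabla f\|_\infty^2/(2\kappa)}\int_\Sigma e^f\,d\mathcal H^n. \tag{2.4}$$
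In particular, every minimal boundary has area at least $W(g)$.

## 3. Proof of Theorem 2

Let $\Sigma=\partial E\in\mathcal M(g)$, and write $W=W(g)$ and $\alpha=n-3$. Constants $C$ depend only on $g$, locally uniformly. By the monotonicity formula,
$$\mathcal H^n(\Sigma\cap B_r(x))\le Cr^n\quad\text{for all }x,r. \tag{3.1}$$

**Step 1: the speed function.** Fix a small $R>0$, and take $\delta$ so small that all $r_i\le R$. Let $\zeta\ge 0$ be a cutoff equal to 1 on $[0,R]$ and to 0 on $[2R,\infty)$. With $\rho_i=\operatorname{dist}(\cdot,x_i)$, set
$$\psi=\sum_i\psi_i,\qquad \psi_i=\zeta(\rho_i)\Big(\frac{4r_i^2}{r_i^2+\rho_i^2}\Big)^{\alpha/2}.$$
Then $\psi$ is smooth, and $\psi\ge2$ on $\overline U$.

On $B_R(x_i)$, the function $q=r_i^2+\rho_i^2$ satisfies $q\le2R^2$, $|\nabla q|^2\le4q$ and $\nabla^2q\ge(2-CR^2)g$. Hence, for every unit vector $e$,
$$\operatorname{tr}_{e^\perp}\nabla^2q^{-\alpha/2}\le\alpha\, q^{-\alpha/2-1}\,(\alpha+2-n+CR^2)\le-\kappa\, q^{-\alpha/2},$$
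provided $R$ is small. Outside $B_R(x_i)$, the $C^2$ norm of $\psi_i$ is at most $Cr_i^\alpha$. Summing over $i$, and using (3.1) for the second estimate, we obtain
$$\operatorname{tr}_{e^\perp}\nabla^2\psi\le-\kappa\psi+C\delta,\qquad \int_\Sigma\psi\le C\delta,\qquad\int_N|\nabla\psi|\le C\delta. \tag{3.2}$$

For $\tau\in[0,1]$ let $\eta_\tau=1-\tau\psi\le 1$. On $\{\eta_\tau>0\}$, the left side of (2.1) is at least
$$\kappa\tau\psi-C\delta+\kappa\eta_\tau=\kappa-C\delta .$$
So for small $\delta$, (2.1) holds with $b=\kappa/2$. Write $d_\tau$ and $E^\tau_s$ for the corresponding objects of Section 2. By Lemma 4, $P(E^\tau_s)\le W$. Moreover, $E^1_s$ agrees with $E$ near $\overline U$ for every $s$.

The paths $\tau\mapsto E^\tau_{\pm1}$ are $L^1$-continuous. To see this, fix $y\notin\Sigma$. The condition $d_\tau(y)<1$ is open in $\tau$. If $\tau_k\to\tau$ and $d_{\tau_k}(y)<1$, then by (2.2) the functions $\eta_{\tau_k}$ have a uniform positive lower bound along the minimizing curves. Hence $d_\tau(y)\le1$. Since $\{d_\tau=1\}$ has zero volume, continuity follows.

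**Step 2: a definite drop in area.** Let $\theta=\max\{1/2,e^{-\kappa/16}\}<1$. We claim that
$$P(E^\tau_{\pm1})\le\theta W+C\delta. \tag{3.3}$$
By (3.2), $\Sigma\cap\{\eta_\tau<3/4\}$ has area at most $C\delta$. Let $X$ be the set of the remaining regular points at which $J_1>\theta$.

For $x\in X$, we have $J_s(x)>1/2$ on $[0,1]$. By (2.3), $\eta_\tau$ must fall below $1/2$ somewhere on $\gamma_x([0,1])$. The map $(x,s)\mapsto\gamma_x(s)$ is injective on $X\times(0,1)$ and has Jacobian $\eta_\tau J_s$. Therefore
$$\tfrac18\mathcal H^n(X)\le\int_X\int_0^1|\nabla\eta_\tau|\,\eta_\tau J_s\,ds\,d\mathcal H^n\le\int_N|\nabla\psi|\le C\delta .$$
Now (2.3) gives (3.3).

**Step 3: the path.** Suppose that $E\triangle F\Subset U$ and $P(F)<P(E)=W$. Then $P(F;U)\le P(E;U)\le C\delta$ by (3.1).

For $\sigma\in[0,1]$ let $U_\sigma=\bigcup_iB_{\sigma r_i}(x_i)$. For a set $G$ of finite perimeter, let
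$$[G]_\sigma=(G\setminus U_\sigma)\cup(F\cap U_\sigma).$$
This is $L^1$-continuous in $\sigma$, and
$$P([G]_\sigma)\le P(G)+P(F;U)+\mathcal H^n(\partial U_\sigma)\le P(G)+C\delta .$$
If $G$ agrees with $E$ near $\overline U$, then $P([G]_1)=P(G)-P(E)+P(F)$.

Concatenate the following paths.

1. $E^0_s$, with $s$ from $-\operatorname{diam}N-1$ to $-1$. The perimeter is at most $e^{-\kappa/2}W$.
2. $E^\tau_{-1}$, with $\tau$ from 0 to 1. The perimeter is at most $\theta W+C\delta$.
3. $[E^1_{-1}]_\sigma$, with $\sigma$ from 0 to 1. The perimeter is at most $\theta W+C\delta$.
4. $[E^1_s]_1$, with $s$ from $-1$ to 1. The perimeter is at most $P(F)$.
5. The analogues of 3, 2 and 1 on the positive side, traversed backwards and ending at $N$.

Choose $\delta$ so that $\theta W+C\delta<W$. This choice does not depend on $\Sigma$, $U$ or $F$. The path joins $\emptyset$ to $N$, and the supremum of its perimeters is less than $W$. This contradiction proves the minimizing property.

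Finally, $\operatorname{sing}\Sigma$ is compact and $\mathcal H^{n-3}$-null, so it is contained in some $U$ as in the theorem. ∎

**Corollary 5.**

(i) *Suppose $g_k\to g$ in $\mathcal R$ and $\partial E_k\in\mathcal M(g_k)$. Then along a subsequence $E_k\to E$ in $L^1$, with $\partial E\in\mathcal M(g)$. The boundaries converge as measures, in Hausdorff distance, and smoothly with multiplicity one near each regular point of $\partial E$.*

(ii) *After decreasing $\delta$, for every $\Sigma\in\mathcal M(g)$ and every $U$ as in Theorem 2, each component of $\operatorname{reg}\Sigma$ meets $N\setminus\overline U$.*

*Proof.* (i) The sets $E_k$ minimize perimeter in all balls of a fixed radius. Apply the compactness and regularity theorems for minimizers, and the continuity of $W$.

(ii) By (3.1) and $\mathcal H^{n-1}(\operatorname{sing}\Sigma)=0$, a cutoff argument shows that each component is stationary in $N$. By monotonicity its area has a uniform positive lower bound. On the other hand, $\mathcal H^n(\Sigma\cap\overline U)\le C\delta$. ∎

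**Remark 6.** Conventions for the width vary, so we recall why $\mathcal M(g)\neq\emptyset$ with ours. For exactly our $W$, [CLS] gives a stationary varifold $\sum k_i|\Sigma_i|$ of mass $W$. It has index at most one and singular set of dimension at most $n-7$, and $k_i=2$ whenever $\Sigma_i$ is one-sided.

Following [B], take $U$ to be one small ball centred on $\Sigma_1$. Apply Lemma 4 and Steps 1–2 to both normals of $\Sigma_1$. Consider the sets $\{d_1<s\}$ for $0\le s\le1$, then $\{d_\tau<1\}$ with $\tau$ from 1 to 0, then $\{d_0<s\}$ for $s\ge1$. They form a path from $\emptyset$ to $N$ which shows that $W<2\mathcal H^n(\Sigma_1)$.

Hence $k_1=1$ and $\Sigma_1$ is two-sided. It bounds, because $H^1(N;\mathbb Z)=0$ by Myers' theorem. By (2.4) its area is $W$.

## 4. Differences of min-max hypersurfaces

Fix $g\in\mathcal R$ and $\Sigma=\partial E\in\mathcal M(g)$. Choose open sets
$$\operatorname{sing}\Sigma\subset O\Subset O'\Subset U$$
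such that, for every metric near $g$, the set $U$ lies in a union of balls as in Theorem 2. Fix $\chi\in C_c^\infty(U;[0,1])$ with $\chi=1$ on $O'$. Put
$$S=\operatorname{reg}\Sigma,\qquad Z=\Sigma\setminus\overline O .$$
Then $Z\Subset S$, and $Z$ meets every component of $S$ by Corollary 5(ii). With $\nu$ the outer normal of $E$, let
$$L=\Delta_S+|A|^2+\mathrm{Ric}(\nu,\nu),\qquad Q(v,w)=\int_S\nabla v\cdot\nabla w-\big(|A|^2+\mathrm{Ric}(\nu,\nu)\big)vw .$$

The next definition takes the place of a boundary condition at the singular set. It uses no information about tangent cones. Write $u_+=\max(u,0)$.

**Definition.** Let $u\in H^2_{\rm loc}(S)$, and let $h\in L^2(Z)$ be extended by zero to $S$. The pair $(u,h)$ is *admissible* if $Lu=h$ and both $(u,h)$ and $(-u,-h)$ satisfy
$$\int_Z\big(u_+^2|\nabla\chi|^2-\chi^2hu_+\big)+Q(u_+,\varphi)+\tfrac12Q(\varphi,\varphi)\ge0\quad\text{for all }\varphi\in C_c^2(S\cap O'). \tag{4.1}$$

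Admissibility is preserved by scalar multiplication. It is also preserved by limits in which $u$ converges in $H^2_{\rm loc}$ and $h$ converges in $L^2$.

**Lemma 7.** *Let $L_k$ be second-order operators, defined on an exhaustion of $S$, whose coefficients converge locally uniformly to those of $L$. Let $w_k\ge0$ be locally integrable on the same sets and bounded in $L^1(Z)$. Suppose that*
$$\limsup_k\int w_kL_k\varphi<\infty\quad\text{for every }\varphi\in C_c^2(S\cap O').$$
*Then $\limsup_k\int_Kw_k<\infty$ for every compact $K\subset S$.*

*Proof.* Let $Y$ be the open set of points of $S$ near which $w_k$ is eventually bounded in $L^1$. It contains $Z$, so it suffices to show that $Y$ is closed in $S$.

A point $x\in S\cap\overline Y\setminus Z$ lies in $O'$. Choose a coordinate ball $\{|y|<1\}\Subset S\cap O'$, centred at a point of $Y$, with $|y(x)|<1/2$. Choose $\vartheta\in(0,1/2)$ with $\{|y|\le\vartheta\}\subset Y$. For $\varphi=(1-|y|^2)_+^m$ we have, in this ball,
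$$L_k\varphi=(1-|y|^2)^{m-2}\big(4m(m-1)a_k^{ij}y_iy_j+O(m)\big),$$
where $a^{ij}_k$ are the leading coefficients of $L_k$.

Fix $m$ large. Then, uniformly for large $k$, the function $L_k\varphi$ is bounded, is nonnegative for $|y|\ge\vartheta$, and has a positive lower bound for $\vartheta\le|y|\le3/4$. The hypothesis now bounds $\int_{|y|\le3/4}w_k$. So $x\in Y$. ∎

Apply Lemma 7 with $L_k=L$ to the positive and negative parts of a normalized sequence of admissible pairs. Its hypothesis follows from (4.1). Together with interior estimates, this shows that every admissible pair satisfies
$$\|u\|_{H^2(K)}\le C_K\big(\|u\|_{L^2(Z)}+\|h\|_{L^2(Z)}\big)\quad\text{for all }K\Subset S. \tag{4.2}$$

**Lemma 8.** *Let $f\in C_c^\infty(N\setminus\overline O)$, let $0\ne t_k\to0$, and put $g_k=e^{2t_kf/n}g$. Suppose $\partial E_k\in\mathcal M(g_k)$ and $E_k\to E$. Write $\partial E_k$ as the normal graph of $u_k$ over an exhaustion of $S$, and put*
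$$\sigma_k=|t_k|+\|u_k\|_{L^2(Z)}.$$
*Then along a subsequence $t_k/\sigma_k\to\tau$ and $u_k/\sigma_k\to u$ in $C^\infty_{\rm loc}(S)$. The pair $(u,\tau\partial_\nu f)$ is admissible.*

*Proof.* In Fermi coordinates $(x,z)$, the $g$-area integrand of the graph of a function $v$ is
$$\mathcal A[v]=\mathcal A(x,v,\nabla v)=1+\tfrac12\big(|\nabla v|^2-(|A|^2+\mathrm{Ric}(\nu,\nu))v^2\big)+O(|v|^3+|\nabla v|^3).$$
The $g_k$-area integrand is $\mathcal A_k[v]=e^{t_kf(x,v)}\mathcal A[v]$.

By Corollary 5, $u_k\to0$ locally smoothly. So $u_k$ solves a linear elliptic equation whose coefficients tend locally smoothly to those of $L$, with right side $t_k(\partial_\nu f+o(1))$. After passing to a subsequence, $t_k/\sigma_k\to\tau$ and $u_k/\sigma_k\to u$ in $C^\infty_{\rm loc}(Z)$, where $Lu=h:=\tau\partial_\nu f$.

*Competitors.* Fix $\varphi\in C^2_c(S\cap O')$. Choose a compact smooth domain $K\subset S$ whose interior contains $\Sigma\setminus O$ and $\operatorname{spt}\varphi$. Let $T$ be a thin Fermi tube over $K$. Put $w_k=(u_k)_+$ and $v_k=\chi w_k$. Define
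$$F_k=\{z<v_k+\sigma_k\varphi\},\quad F_k'=\{z<u_k-v_k\}\qquad\text{in }T,$$
$$F_k=E\cup E_k,\quad F_k'=E\cap E_k\qquad\text{outside }T.$$
The definitions agree near $\partial T$. For large $k$, we have $F_k\triangle E\Subset U$ and $F_k'\triangle E_k\Subset U$.

Outside $T$, all the boundaries involved lie in $O$, where $g_k=g$. There the perimeters of $E\cup E_k$ and $E\cap E_k$ sum to at most those of $E$ and $E_k$. Theorem 2 therefore gives
$$0\le P_g(F_k)-P_g(E)+P_{g_k}(F_k')-P_{g_k}(E_k)\le I_k+II_k, \tag{4.3}$$
where
$$I_k=\int_K\mathcal A[v_k]-\mathcal A[0]+\mathcal A_k[u_k-v_k]-\mathcal A_k[u_k],\qquad II_k=\int_K\mathcal A[v_k+\sigma_k\varphi]-\mathcal A[v_k].$$

*The term $I_k$.* Near $\Sigma\cap\overline O$ we have $\chi=1$ and $f=0$, so the integrand vanishes there almost everywhere. It is thus supported in a fixed compact subset of $Z$. Taylor expansion gives
$$\sigma_k^{-2}I_k\to-Q\big(\chi u_+,(1-\chi)u_+\big)-\int\chi hu_+=\int_Z\big(u_+^2|\nabla\chi|^2-\chi^2hu_+\big).$$
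For the equality, test $Lu=h$ with $\chi(1-\chi)u_+$ and use the identity
$$\nabla(\beta w)\cdot\nabla(\beta'w)=\nabla w\cdot\nabla(\beta\beta'w)+w^2\,\nabla\beta\cdot\nabla\beta'. \tag{4.4}$$

*The term $II_k$.* On $\operatorname{spt}\varphi$ we have $v_k=w_k$. Let $D$ denote differentiation of $\mathcal A$ in its last two arguments. Let $Q_k$ be the bilinear form with coefficient matrix
$$\int_0^1D^2\mathcal A(x,su_k,s\nabla u_k)\,ds.$$
These coefficients converge locally smoothly to those of $Q$.

We have $D\mathcal A(x,0,0)=0$, and almost everywhere $(w_k,\nabla w_k)$ equals either $(u_k,\nabla u_k)$ or $(0,0)$. So the first variation of $\int\mathcal A$ at $w_k$ in the direction $\varphi$ is *exactly* $Q_k(w_k,\varphi)$. Hence
$$\sigma_k^{-2}II_k=Q_k(w_k/\sigma_k,\varphi)+\tfrac12Q(\varphi,\varphi)+o(1).$$
This step uses no bound on $w_k/\sigma_k$.

*Conclusion.* Write $Q_k(w,\varphi)=-\int wL_k\varphi$. By (4.3), Lemma 7 applies to $w_k/\sigma_k$. Passing to complements treats $(-u_k)_+$ in the same way. So $u_k/\sigma_k$ is locally bounded in $L^1$ on all of $S$, and by interior estimates it subconverges in $C^\infty_{\rm loc}(S)$. Dividing (4.3) by $\sigma_k^2$ and letting $k\to\infty$ gives (4.1), for both signs. ∎

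## 5. Moving the min-max hypersurface to one side

### Almost every conformal perturbation

Fix $g_0\in\mathcal R$. Choose functions $f_1,f_2,\ldots\in C^\infty(N)$ such that, for every open $Y\subset N$, the span of those $f_j$ supported in $Y$ is $C^1$-dense in $C_c^\infty(Y)$. Let $\mathcal F$ be the span of all the $f_j$.

Give the cube $\mathcal C=[-1,1]^{\mathbb N}$ its product topology and uniform product probability measure. For $a\in\mathcal C$ put
$$g_a=\exp\Big(\frac2n\sum_ja_jf_j\Big)g_0 .$$
After rescaling the $f_j$, the map $a\mapsto g_a$ is continuous from $\mathcal C$ into any prescribed neighbourhood of $g_0$ in $\mathcal R$. Take this neighbourhood so small that one $\kappa$ and one $\delta$ work throughout it, and distances change by at most a factor 2.

Call an open set *small* if it is covered by finitely many $g_0$-balls with $\sum(2r_i)^{n-3}\le\delta$. Theorem 2 applies in a small set for every metric in this neighbourhood.

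By (2.4), for $\Sigma\in\mathcal M(g_a)$ and $\|f\|_{C^1}\le1$,
$$W(e^{2f/n}g_a)\le W(g_a)+\int_\Sigma f\,d\mathcal H^n_{g_a}+C\|f\|_{C^1}^2. \tag{5.1}$$
So $W(g_a)$ is semiconcave as a function of $(a_1,\dots,a_m)$, for each $m$. Every $\Sigma\in\mathcal M(g_a)$ supplies a supergradient $(\int_\Sigma f_j)_{j\le m}$. First derivatives of widths were used in a similar way in [MNS].

We use Alexandrov's theorem in the following form [V, Theorem 14.25]. At almost every point $a$, a semiconcave function on a domain in $\mathbb R^m$ has a gradient $p$ and a symmetric Hessian $B$, and all its supergradients at $a+v$ equal $p+Bv+o(|v|)$.

By Fubini's theorem, there is a Borel set $\mathcal D\subset(-1,1)^{\mathbb N}$ of full measure on which this holds for every $m$. Each $a\in\mathcal D$ has two properties.

- All members of $\mathcal M(g_a)$ give the same integral to each $f_j$. Hence $\mathcal M(g_a)$ has a single element $\Sigma_a$.
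- There is a symmetric bilinear form $B$ on $\mathcal F$ such that, for $f,f'\in\mathcal F$ and any choices $\Sigma^t\in\mathcal M(e^{2tf/n}g_a)$,
$$\int_{\Sigma^t}f'=\int_{\Sigma_a}f'+tB(f,f')+o(t). \tag{5.2}$$
Each integral is taken with respect to the corresponding metric.

**Proposition 9.** *Let $a\in\mathcal D$ with $\operatorname{sing}\Sigma_a\neq\emptyset$. Let $\operatorname{sing}\Sigma_a\subset V\Subset U$, with $V$ open and $U$ small. Then there are $c>0$ and a finite rational combination $f$ of the $f_j$, vanishing on $V$, such that*
$$\operatorname{dist}(\Sigma_a\cap V,\ \Sigma^t\cap V)\ge c|t|$$
*for all sufficiently small $t$ and all $\Sigma^t\in\mathcal M(e^{2tf/n}g_a)$.*

*Proof.* Use the notation of Section 4 with $g=g_a$, $\Sigma=\Sigma_a$ and $V\Subset O\Subset O'\Subset U$. Let $\mathcal F_O$ be the span of those $f_j$ supported in $N\setminus\overline O$. The functions $\partial_\nu f$ with $f\in\mathcal F_O$ are dense in $L^2(Z)$, even if we allow only rational coefficients.

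**Step 1: differentiating the hypersurface.** Let $f\in\mathcal F_O$. By uniqueness and Corollary 5, $\Sigma^t\to\Sigma$ as $t\to0$. Write $\Sigma^t=\partial E^t$ with $E^t\to E$, and let $u^t$ be its graph function.

Apply Lemma 8 to any sequence $t_k\to0$. For $f'\in\mathcal F$ supported away from $\operatorname{sing}\Sigma$,
$$\int_{\Sigma^{t_k}}f'=\int_\Sigma f'+\int_Su^{t_k}\partial_\nu f'+t_k\int_\Sigma ff'+O(\sigma_k^2).$$
Comparing with (5.2) gives
$$\int_Su\,\partial_\nu f'=\tau B'(f,f'),\qquad\text{where } B'(f,f')=B(f,f')-\int_\Sigma ff'.$$
These identities determine $u$ from $\tau$. If $\tau=0$, they force $u=0$, which contradicts $|\tau|+\|u\|_{L^2(Z)}=1$.

So $\tau\ne0$, and $u/\tau$ does not depend on any choices. Thus $u^t/t$ converges in $C^\infty_{\rm loc}(S)$ to a function $u_f$ that is linear in $f$. The pair $(u_f,\partial_\nu f)$ is admissible. Since $B'$ is symmetric,
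$$\int_Zu_f\,\partial_\nu f'=\int_Zu_{f'}\,\partial_\nu f\qquad\text{for } f,f'\in\mathcal F_O. \tag{5.3}$$

**Step 2: a Green operator.** We claim that $\|u_f\|_{L^2(Z)}\le C\|\partial_\nu f\|_{L^2(Z)}$ on $\mathcal F_O$.

Otherwise there are $f^{(k)}$ with $\|u_{f^{(k)}}\|_{L^2(Z)}=1$ and $\partial_\nu f^{(k)}\to0$ in $L^2(Z)$. By (4.2), a subsequence of $u_{f^{(k)}}$ converges in $L^2(Z)$ to a function of norm one. By (5.3), this function is orthogonal to every $\partial_\nu f'$ with $f'\in\mathcal F_O$. This contradicts density.

By the claim and (4.2), the map $\partial_\nu f\mapsto u_f$ extends to a continuous linear map
$$\mathcal G:L^2(Z)\to H^2_{\rm loc}(S).$$
Every pair $(\mathcal Gh,h)$ is admissible. As an operator on $L^2(Z)$, $\mathcal G$ is compact.

**Step 3: a positive derivative.** By compactness, $I-\lambda\mathcal G$ is invertible on $L^2(Z)$ for arbitrarily large $\lambda$. For such $\lambda$, solve $h-\lambda\mathcal Gh=-\lambda$ and put $u=\mathcal Gh$. Then
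$$Lu=h=\lambda(u-1)1_Z .$$

Let $w=(-u)_+$, so that $hw\le-\lambda w^2$ on $Z$. Inequality (4.1) for $(-u,-h)$, with $\varphi=0$, gives
$$\lambda\int_Z\chi^2w^2\le\int_Zw^2|\nabla\chi|^2 .$$
Next, test the equation with $(1-\chi)^2w$, which has compact support in $Z$. By (4.4),
$$\lambda\int_Z(1-\chi)^2w^2\le\int_Zw^2|\nabla\chi|^2-Q\big((1-\chi)w,(1-\chi)w\big)\le C\int_Zw^2 .$$
Adding the two estimates gives $\frac\lambda2\int_Zw^2\le C\int_Zw^2$, with $C$ independent of $\lambda$. Fix $\lambda>2C$. Then $w=0$ on $Z$.

Now (4.1) reads $Q(w,\varphi)+\frac12Q(\varphi,\varphi)\ge0$. Scaling $\varphi$ shows that $Q(w,\varphi)=0$. So $Lw=0$ on $S\cap O'$, and hence on $S$. Since $Z$ meets every component of $S$, the strong maximum principle gives $w\equiv0$.

Thus $u\ge0$ and $(L-\lambda)u\le0$ on $S$, with $(L-\lambda)u=-\lambda$ on $Z$. By the weak Harnack inequality, $u>0$ on $S$.

Approximate $h$ in $L^2(Z)$ by $\partial_\nu f$, with $f\in\mathcal F_O$ a rational combination. Since $L(u_f-u)=0$ on $S\cap O$, the function $u_f$ approximates $u$ uniformly on the compact set $\Sigma\cap\partial V$. Fix $f$ such that
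$$u_f>0\quad\text{on }\Sigma\cap\partial V. \tag{5.4}$$

**Step 4: separation.** Let $t>0$ be small. The case $t<0$ follows by taking complements. By (5.4), we have $E\subset E^t$ near $\partial V$, and
$$\operatorname{dist}(\Sigma\cap\partial V,\ \Sigma^t)\ge ct,\qquad\operatorname{dist}(\Sigma^t\cap\partial V,\ \Sigma)\ge ct. \tag{5.5}$$
The two metrics agree on $O$.

*The sets are nested in $V$.* Inside $V$, replace $E$ by $E\cap E^t$ and replace $E^t$ by $E\cup E^t$. Both changes are compactly supported in $V$, and the sum of the perimeters does not increase. By Theorem 2, the first new set $F$ satisfies $P(F)=P(E)$. So it also minimizes perimeter in $U$.

Hence $\partial F$ is a minimal boundary. By Corollary 5(ii), it contains an open part of every component of $S$. Removing $\operatorname{sing}\partial F$ does not disconnect these components, so unique continuation gives $S\subset\partial F$. The areas agree, so $F=E$. That is, $E\cap V\subset E^t$.

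*The boundaries are disjoint in $V$.* Suppose that their regular parts meet in $V$. The strong maximum principle and unique continuation then put a whole component of $S\cap V$ inside $\Sigma^t$. By Corollary 5(ii), the closure of that component meets $\partial V$. This contradicts (5.5).

Simon's strict maximum principle [Si] states that two minimizing boundaries with disjoint regular parts have disjoint supports. Hence $\Sigma\cap\Sigma^t\cap V=\emptyset$.

*The distance bound.* Take a shortest geodesic between $\Sigma\cap\overline V$ and $\Sigma^t\cap\overline V$. Its length is positive and tends to zero with $t$, so it lies in $O$.

Suppose that both endpoints lie in $V$. By (T) they are regular points, and the geodesic meets two $g$-minimal hypersurfaces orthogonally. Sum the second variations of its length over a parallel orthonormal normal frame, as in Frankel's argument [F]. The result is $-\int\mathrm{Ric}(\dot\gamma,\dot\gamma)<0$, which contradicts minimality of the length.

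So one endpoint lies on $\partial V$, and (5.5) gives the bound. ∎

## 6. Proof of Theorem 1

Call a minimal boundary *good* if it is smooth (when $n+1\le11$), or if its singular set has dimension at most $n-10-\epsilon_n$ (when $n+1\ge12$).

**Claim.** *$\Sigma_a$ is good for almost every $a\in\mathcal D$.*

*Proof.* By Corollary 5, singular sets are upper semicontinuous under convergence of members of $\mathcal M$. So are their Hausdorff contents $\mathcal H^d_\infty$. Hence the set of $a\in\mathcal D$ for which $\Sigma_a$ is not good is Borel.

Fix a countable base for $N$ that is closed under finite unions. Consider the countably many tuples $(V_0,V,v,m)$ in which:

- $V_0\Subset V$ belong to the base, and $V$ is small;
- $v$ is a nonzero finitely supported rational sequence, and $\sum v_jf_j$ vanishes on $V$;
- $m$ is a positive integer.

For each tuple, let $\mathcal X$ be the set of $a\in\mathcal D$ such that:

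1. $\operatorname{sing}\Sigma_a\subset V_0$;
2. for every $|t|\le1/m$, we have $a+tv\in\mathcal C$, and some $\Sigma'\in\mathcal M(g_{a+tv})$ satisfies
$$\operatorname{dist}_{g_0}(\Sigma_a\cap V,\ \Sigma'\cap V)\ge|t|/m.$$

By Corollary 5, the first condition is relatively open in $\mathcal D$ and the second is relatively closed. So $\mathcal X$ is Borel. By Proposition 9, the sets $\mathcal X$ cover all $a\in\mathcal D$ for which $\Sigma_a$ is singular.

Fix a tuple, a line $t\mapsto a+tv$, and an interval $I$ of length $1/m$. Along this line the metric on $V$ is constant. Consider the family
$$\mathscr F=\{\Sigma_{a+tv}\cap V:\ t\in I,\ a+tv\in\mathcal X\}.$$
By Theorem 2, its members are minimizing boundaries in $V$. Their singular sets lie in $V_0\Subset V$.

By condition 2 and uniqueness on $\mathcal D$, the members with parameters $t$ and $t'$ are at $g_0$-distance at least $|t-t'|/m$. So they are pairwise disjoint, and $t$ is a Lipschitz function on their union.

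By Theorem 3, $\Sigma_{a+tv}$ is good for almost every such $t$. Fubini's theorem and a countable union prove the claim. ∎

The metric $g_0$ and its neighbourhood were arbitrary. So the metrics $g$ for which $\mathcal M(g)$ consists of a single good hypersurface are dense in $\mathcal R$.

**Proof of (b).** Fix a rational $d>n-10-\epsilon_n$ and an integer $k\ge 1$. Consider the set of $g\in\mathcal R$ such that $\mathcal M(g)$ has diameter less than $1/k$ in Hausdorff distance, and every member $\Sigma$ satisfies $\mathcal H^d_\infty(\operatorname{sing}\Sigma)<1/k$. This set is open by Corollary 5, and we have just shown that it is dense. Intersecting over $d$ and $k$ proves (b).

**Proof of (a).** Let $\mathcal U$ be the set of $g\in\mathcal R$ for which $\mathcal M(g)$ consists of a single smooth nondegenerate hypersurface.

The set $\mathcal U$ is open. Indeed, let $g\in\mathcal U$ and let $g'$ be near $g$. By Corollary 5, every member of $\mathcal M(g')$ is a small smooth graph over the member of $\mathcal M(g)$. By the implicit function theorem there is only one such minimal graph, and it is nondegenerate.

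For density, take $g$ with a smooth $\Sigma\in\mathcal M(g)$. We use a standard conformal perturbation (compare [IMN]). Let $\rho\ge0$ be smooth, equal to $\operatorname{dist}(\cdot,\Sigma)^2$ near $\Sigma$, and positive off $\Sigma$. For small $\varepsilon>0$ put $g^\varepsilon=e^{2\varepsilon\rho/n}g\in\mathcal R$.

The hypersurface $\Sigma$ is still minimal and has the same area. Since $g^\varepsilon\ge g$, inequality (2.4) gives $W(g^\varepsilon)=W(g)$. So $\Sigma\in\mathcal M(g^\varepsilon)$. Its Jacobi operator is now $L-2\varepsilon$, which is invertible for small $\varepsilon>0$.

Let $\Sigma'\in\mathcal M(g^\varepsilon)$. Apply (2.4) at $g^\varepsilon$ with $f=-s\rho$, where $0<s<\varepsilon$. This gives
$$W(g)=W(g^{\varepsilon-s})\le W(g)-s\int_{\Sigma'}\rho+Cs^2 .$$
Letting $s\to0$ gives $\int_{\Sigma'}\rho=0$. So $\Sigma'\subset\Sigma$, and equality of areas gives $\Sigma'=\Sigma$. Thus $g^\varepsilon\in\mathcal U$, and $\mathcal U$ is dense.

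Finally, for $g\in\mathcal U$ the unique member of $\mathcal M(g)$ has index at most one by Remark 6. It has index at least one because $Q(1,1)<0$. ∎
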